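# Infinitely many growth rates for off-diagonal Ramsey numbers of 3-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(H,n)$ be the Ramsey number of a fixed 3-graph $H$ against the complete 3-graph on $n$ vertices. In all previously determined cases, its growth is polynomial, quasipolynomial or exponential. For every $k\ge1$ we construct a 3-graph $H_k$ with
$$r(H_k,n)=2^{2^{\Theta\left((\log n)^{k/(k+1)}\right)}}.$$
Thus infinitely many growth rates lie strictly between quasipolynomial and exponential. We also construct linear 3-graphs, of arbitrarily large girth, with $r(H,n)\ge 2^{\Omega(\sqrt n)}$. This determines the largest tower height of off-diagonal Ramsey numbers of linear hypergraphs in every uniformity. These results answer two problems of Conlon, He, Nie and Post.

## 1. Introduction

For an $\ell$-uniform hypergraph ($\ell$-graph) $H$, let $r(H,n)$ be the least $N$ such that every $\ell$-graph on $N$ vertices contains a copy of $H$ or an independent set of size $n$. Logarithms have base 2, and $\alpha(G)$ is the independence number of $G$.

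### Previous results

Erdős and Rado [7] proved that $r(H,n)\le 2^{n^{O(1)}}$ for every fixed 3-graph $H$. Three kinds of growth are known to occur.

* **Polynomial.** Erdős and Hajnal [5] showed that $r(H,n)=n^{O(1)}$ when $H$ is iterated tripartite. Gishboliner, Hajebi and Li [9] recently proved the converse, which was conjectured in [2].
* **Quasipolynomial.** Conlon, He, Nie and Post [3] proved $r(H,n)\le 2^{(\log n)^{O(1)}}$ for all "forward-doubleable" 3-graphs, including the Fano plane. There are 3-graphs with $r(H,n)=2^{\Theta(\log^2 n)}$; see [3] and the earlier work cited there.
* **Exponential.** We have $r(H,n)=2^{n^{\Theta(1)}}$ for $H=K_4^{(3)}$ [5], and more generally for every $H$ that is not "forward laminar" [3].

With the polynomial case settled, the natural next question is whether this list is complete. The concluding section of [3] asks whether there is a quasipolynomial-to-exponential transition, or whether instead some $H$ satisfies
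$$(\log n)^{\omega(1)}\le \log r(H,n)\le n^{o(1)}.$$

It also asks whether $r(H,n)$ is at most quasipolynomial whenever $H$ is *linear*, meaning that any two edges share at most one vertex. The best lower bound was due to Conlon, Fox, Gunby, He, Mubayi, Suk and Verstraëte [1]: for every $C$, some linear 3-graph has $r(H,n)\ge 2^{(\log n)^C}$ for large $n$. He, Nie, Wigderson and Yu [10] extended this to $\mathrm{twr}_{\ell-2}(2^{(\log n)^C})$ for linear $\ell$-graphs, where $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{i+1}(x)=2^{\mathrm{twr}_i(x)}$. The general upper bound is $\mathrm{twr}_{\ell-1}(n^{O(1)})$ [7].

### New results

**Theorem 1.** For every $k\ge1$ there is an explicit 3-graph $H_k$, with $480k-38$ vertices, such that
$$\log\log r(H_k,n)=\Theta\big((\log n)^{k/(k+1)}\big).$$
The implied constants depend only on $k$.

So there is no quasipolynomial-to-exponential transition, and no finite list of growth types covers all 3-graphs. By the results of [3] quoted above, each $H_k$ is forward laminar but not forward-doubleable.

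**Theorem 2.** For every $g\ge2$ there is a 3-graph $H$ with no Berge cycle of length at most $g$ such that
$$r(H,n)>2^{\lfloor\sqrt{n/30}\rfloor}\qquad\text{for all } n\ge30.$$
In particular, $H$ is linear.

**Corollary 3.** For every $\ell\ge3$ there is a linear $\ell$-graph $H$ with $r(H,n)\ge \mathrm{twr}_{\ell-1}(\Omega(\sqrt n))$. This tower height is the largest possible for any fixed $\ell$-graph.

*Proof.* Proposition 1.3 of [10] states that for $\ell\ge4$ and every linear $(\ell-1)$-graph $H$, some linear $\ell$-graph $H'$ satisfies $r(H',2n+2\ell)>2^{r(H,n)-1}$. Apply it repeatedly, starting from Theorem 2. ∎

### Method

Our lower-bound constructions live on the leaves of a binary tree of depth $L$. The new ingredient is a sparse random set of *marks* on pairs (node, leaf). An edge requires one mark to be present and up to $O(L)$ others to be absent. This costs only a polynomial factor in $L$ in the edge probability, but it lets two edges exclude each other even when they share just one vertex.

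For Theorem 1, marks turn an ordered 4-uniform Ramsey problem on the *levels* of the tree into an ordinary 3-uniform problem on its leaves. The upper bound shows that this 4-uniform problem governs every $H_k$-free 3-graph.

We also use several known tools: stepping-up [6], random labels on pairs to control tight components [2, 3], and forward triples and iterated bipartitioning as in [3].

### Notation

Order $\{0,1\}^L$ lexicographically. Write $x|_i$ for the prefix of $x$ of length $i$. Write $x\wedge y$ for the longest common prefix of $x$ and $y$, and $\delta(x,y)$ for its length. The *cylinder* of a word $\nu$ is the set of members of $\{0,1\}^L$ with prefix $\nu$.

For $x<y<z$, the numbers $\delta(x,y)$ and $\delta(y,z)$ differ, and $\delta(x,z)$ is the smaller one. So every triple has a unique *closest pair*, the pair maximizing $\delta$. The triple is *forward* if its closest pair is $\{x,y\}$. Finally, write
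$$xx'\prec y\quad\text{if}\quad x<y\ \text{ and }\ \delta(x,x')>\delta(x,y).$$
Here $x=x'$ is allowed.

## 2. Linear 3-graphs: proof of Theorem 2

Call an $h$-vertex 3-graph *mixing* if $h\ge64$ and any three disjoint vertex sets of size at least $h/64$ are all met by a single edge.

**Mixing 3-graphs of large girth exist.** Include each triple independently with probability $C/h^2$, where $C=16\cdot64^3$. For three given sets as above, the expected number of edges meeting all three is at least $16h$. By Chernoff's bound, there are fewer than $8h$ with probability at most $e^{-2h}$. There are at most $4^h$ choices of the sets. The expected number of Berge cycles of length $j$ is at most $C^j$. So for large $h$, with high probability we can delete fewer than $h$ edges to destroy all cycles of length at most $g$ and leave a mixing 3-graph.

It remains to prove the bound for every mixing $H$.

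**The construction.** Put $L=\lfloor\sqrt{n/30}\rfloor$. For each binary word $\nu$ of length less than $L$ and each $z\in\{0,1\}^L$, *mark* the pair $(\nu,z)$ independently with probability $1/(2L)$. For distinct $x,y\in\{0,1\}^L$, let
$$P(x,y)=\{x|_i,\ y|_i:\ \delta(x,y)\le i<L\}.$$
This is the interior of the path from $x$ to $y$ in the tree. A triple $xyz$ with closest pair $\{x,y\}$ is an edge of $G$ if $x\wedge y$ is the one and only $\nu\in P(x,y)$ for which $(\nu,z)$ is marked.

**Independent sets.** Fix a set of $n$ vertices. Repeatedly remove from it a pair $\{x,y\}$ with $\delta(x,y)$ maximal. No remaining vertex has prefix $x\wedge y$. Hence the sets $P(x,y)$ of the removed pairs are disjoint, and $\{x,y\}$ is the closest pair of $xyz$ for every remaining $z$.

This gives $\sum_{1\le i\le n/2}(n-2i)\ge n^2/5$ triples that depend on disjoint sets of marks. Each is an edge with probability at least $\frac1{2L}(1-\frac1{2L})^{2L-1}\ge\frac1{6L}$. The expected number of independent $n$-sets is therefore at most $2^{Ln}e^{-n^2/(30L)}<1$. Fix an outcome with $\alpha(G)<n$.

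**$G$ contains no copy of $H$.** Suppose it does. Walk down from the root, always moving to a child whose cylinder contains at least half of the current vertices of $H$. We pass cylinders $C_3\supset C_2\supset C_1$ in which the numbers of vertices of $H$ lie in $(h/4,h/2]$, $(h/16,h/8]$ and $(h/64,h/32]$, respectively. So each of
$$C_1,\qquad C_2\setminus C_1,\qquad C_3\setminus C_2$$
contains at least $h/64$ vertices of $H$, and at least $h/2$ vertices of $H$ lie outside $C_3$.

Since $H$ is mixing, all but fewer than $2h/64$ of its vertices $z\notin C_3$ lie in two edges $xyz$ and $x'y'z$ with
$$x,x'\in C_1,\qquad y\in C_2\setminus C_1,\qquad y'\in C_3\setminus C_2.$$
The first edge shows that $(x\wedge y,z)$ is marked. But $x\wedge y$ belongs to $P(x',y')$ and differs from $x'\wedge y'$. This contradicts the second edge. ∎

## 3. The 3-graphs $H_k$

Fix $k\ge 1$. From now on, constants may depend on $k$.

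**An ordered matching.** We write the edges of an ordered 4-graph as increasing tuples. We define an ordered 4-graph $P_k$ on $8k$ vertices. Its vertex set consists of three consecutive intervals: the *head*, the *body* and the *tail*.

Let $P_0$ be empty. To obtain $P_j$ from $P_{j-1}$:

* insert new vertices $u'<u<t<v$ between the head and the body;
* insert new vertices $t'<v'<s'<s$ between the body and the tail;
* add the edges $(u,t,v,s)$ and $(u',t',v',s')$.

The vertices $u',u$ join the head, $s',s$ join the tail, and the other four join the body. For example, $P_1$ has edges $(2,3,4,8)$ and $(1,5,6,7)$.

Thus $P_k$ is a perfect matching of $[8k]$, and its edges can be listed as $(u_i,t_i,v_i,s_i)$, $1\le i\le 2k$, so that
$$\max_i u_i<t_1<v_1<t_2<v_2<\dots<t_{2k}<v_{2k}<\min_i s_i.\tag{1}$$

**Two gadgets.** An *arrow* from $x$ to $y$ consists of six new vertices $a,b,c,d,e,f$ and the seven edges
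$$def,\quad xef,\quad aef,\quad bef,\quad dyf,\quad dcf,\quad abc.$$
A *bracket* on $(x,x';y)$ consists of three new vertices $a,b,c$, the edge $abc$, and six arrows:
$$a\to x,\quad a\to x',\quad x\to b,\quad x'\to b,\quad b\to c,\quad c\to y.$$
Every gadget has its own new vertices.

A *homomorphism* of 3-graphs is a vertex map sending edges to edges. For vertices of any 3-graph $G$, write $x\to y$ if there is a homomorphism from an arrow to $G$ sending its ends to $x$ and $y$. Define $[x,x';y]$ in the same way using a bracket.

**Definition of $H_k$.** The *core* has vertices $o,p_1,\dots,p_{8k}$. For each edge $(u,t,v,s)$ of $P_k$, it has two more vertices $q_t,q_s$ and the three edges
$$o\,p_v\,p_u,\qquad q_t\,p_t\,p_u,\qquad q_s\,p_s\,p_v.\tag{2}$$
To obtain $H_k$, add a bracket on $(o,p_{i+1};p_i)$ for each $1\le i<8k$, and a bracket on $(o,q_i;p_i)$ for each vertex $q_i$. The number of vertices is $(12k+1)+39(12k-1)=480k-38$.

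Let $H_k^-$ be obtained from $H_k$ by deleting the new vertices of all arrows. It is the disjoint union of the core and some single edges. It is tripartite: for each edge $(u,t,v,s)$ of $P_k$, give $o,q_t,q_s$ colour 1, give $p_v,p_t$ colour 2, and give $p_u,p_s$ colour 3.

## 4. The lower bound in Theorem 1

Let $m$ be large and put $L=2^{m^k}$.

### 4.1 A 4-graph on the levels

**Lemma 4.** There is an ordered 4-graph $\mathcal F$ on $\{0,\dots,L-1\}$ such that every set of $3km$ vertices contains an edge, and no $2k$ edges satisfy (1).

*Proof.* For distinct vertices $a,b$, let $h(a,b)\in\{0,\dots,m^k-1\}$ be the most significant position in which their binary expansions differ. For distinct $h,h'\in\{0,\dots,m^k-1\}$, let $\Delta(h,h')\in\{0,\dots,k-1\}$ be the most significant position in which their base-$m$ expansions differ. Neither function decreases when the interval between its arguments is enlarged.

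For $u<t<v<s$, put $(h_1,h_2,h_3)=(h(u,t),h(t,v),h(v,s))$. Note that $h_1\ne h_2$ and $h_2\ne h_3$. Declare $(u,t,v,s)$ an edge if one of the following holds:

* (a) $h_1<h_2>h_3$;
* (b) $h_1>h_2>h_3$ and $\Delta(h_1,h_2)<\Delta(h_2,h_3)$;
* (c) $h_1<h_2<h_3$ and $\Delta(h_1,h_2)>\Delta(h_2,h_3)$.

The reflection $a\mapsto L-1-a$ preserves the edges as sets.

Let $a_1<\dots<a_j$ be an independent set. By (a), the sequence $h(a_i,a_{i+1})$ first decreases and then increases. By (b), the successive values of $\Delta$ along the decreasing part are non-increasing. While $\Delta$ stays constant, one fixed base-$m$ digit strictly decreases. So the decreasing part has at most $k(m-1)$ steps. By (c), the same holds for the increasing part. Hence $j\le 2k(m-1)+2<3km$.

Now suppose that $2k$ edges satisfy (1). Put $a=\max u_i$, $b=\min s_i$ and $g=h(a,b)$. Binary digit $g$ splits $[a,b]$ into a lower and an upper interval. At most one pair $\{t_i,v_i\}$ meets both, so one interval contains $k$ of these pairs. By reflection, assume that it is the upper one. Renumber these pairs as $t_1<v_1<\dots<t_k<v_k$.

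Put $g_i=h(t_i,v_i)$ for $i\le k$, and $g_{k+1}=h(v_k,b)$. Since $h(u_i,t_i)\ge g>g_i$, the $i$th edge has type (b). Therefore
$$h(u_i,t_i)\ge g>g_i>h(v_i,s_i)\ge g_{i+1},$$
and
$$\Delta(g,g_i)\le\Delta(h(u_i,t_i),g_i)<\Delta(g_i,h(v_i,s_i))\le\Delta(g,g_{i+1}).$$
This gives $k+1$ distinct values of $\Delta$, a contradiction. ∎

### 4.2 The construction

Give each pair of vertices of $\{0,1\}^L$ a uniformly random *label* from $E(\mathcal F)$. Mark each pair $(\nu,z)$, where $|\nu|<L$ and $z\in\{0,1\}^L$, with probability $1/L$. All these choices are independent.

A triple $x<y<z$ is an edge of $G$ if there is an edge $(u,t,v,s)$ of $\mathcal F$ such that:

* **(G1)** $\delta(y,z)=u$, $\delta(x,y)=v$, and all three pairs have label $(u,t,v,s)$;
* **(G2)** $(x|_v,z)$ is marked;
* **(G3)** $(x|_i,z)$ is unmarked for $t\le i<v$;
* **(G4)** $(x|_i,y)$ is unmarked for $s\le i<L$.

Every edge is forward, since $u<v$.

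**Lemma 5.** There is no homomorphism from $H_k$ to $G$.

*Proof.* The *parts* of an edge $x<y<z$ with label $(u,t,v,s)$ are the cylinders of $x|_v0$, $x|_v1$ and $x|_u1$. They are disjoint, and each contains one vertex of the edge. Any pair in the edge determines the parts, through its label and its smaller vertex. So if two edges share a pair, they have the same parts, and their third vertices lie in the same part.

*If $x\to y$, then $x<y$.* In the notation of the arrow, $x,a,b$ lie in one part of $def$, and $y,c$ lie in another. Thus $\{a,b\}$ is the closest pair of the forward edge $abc$, so $a,b<c$. The first part therefore precedes the second, and $x<y$.

*If $[x,x';y]$, then $xx'\prec y$.* In the notation of the bracket, $a<x,x'<b<c<y$. Since $abc$ is forward,
$$\delta(x,x')\ge\delta(a,b)>\delta(b,c)\ge\delta(x,y).$$

Suppose now that a homomorphism exists, and identify the vertices of $H_k$ with their images. Put $d_i=\delta(o,p_i)$. The brackets give
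$$o<p_i,\qquad d_1<d_2<\dots<d_{8k},\qquad oq_i\prec p_i.$$
In particular $o<p_{8k}<\dots<p_1$, and $q_i<p_i$ with $q_i\wedge p_i=o|_{d_i}$.

Fix an edge $(u,t,v,s)$ of $P_k$. By (G2), the last two edges in (2) show that $(o|_{d_t},p_u)$ and $(o|_{d_s},p_v)$ are marked. The first edge in (2) has a label $(d_u,t^*,d_v,s^*)\in E(\mathcal F)$. Conditions (G3) and (G4) force
$$d_t<t^*<d_v\qquad\text{and}\qquad d_s<s^*.$$
So the $2k$ labels obtained in this way satisfy (1), contradicting Lemma 4. ∎

### 4.3 Independent sets

**Lemma 6.** Let $Q\ge2$ and $j\ge1$ be integers, and let $S\subseteq\{0,1\}^L$ have size at least $(4QL^2)^j$. There are a $j$-element set $D\subseteq\{0,\dots,L-1\}$ and nonempty sets $S_d\subseteq\{0,1\}^d$ for $d\in D\cup\{L\}$, with $S_L=S$, that have the following property. Whenever $d<d'$ and $\nu\in S_d$, each of $\nu0$ and $\nu1$ is a prefix of at least $Q$ words in $S_{d'}$.

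*Proof.* Suppose we have a set $T$ of at least $4QL^2$ words of a common length $d'\le L$. Call a word *heavy* if it is a prefix of at least $Q$ members of $T$. Assign each member of $T$ to its longest heavy prefix. Each heavy word receives fewer than $2Q$ members, so there are at least $|T|/(2Q)$ heavy words.

The heavy words form a tree with at most $L$ levels, and hence with at least $|T|/(2QL)$ leaves. So at least $|T|/(2QL)-1\ge|T|/(4QL)$ words have two heavy children. At least $|T|/(4QL^2)$ of these have the same length $d<d'$. Take them as $S_d$.

Perform this step $j$ times, starting with $T=S$ and then using the set just found. The required property holds for consecutive lengths, and therefore for all $d<d'$. ∎

**Lemma 7.** With positive probability, $\alpha(G)<L^{99km}$.

*Proof.* Put $q=L^{15}$. A *configuration* consists of an edge $(u,t,v,s)$ of $\mathcal F$ and $3q^2$ distinct vertices $x_{ab},y_{ac},z_{bc}$, for $a,b,c\in[q]$, such that:

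* $x_{ab}<y_{ac}<z_{bc}$, with $\delta(x_{ab},y_{ac})=v$ and $\delta(y_{ac},z_{bc})=u$;
* the prefix $x_{ab}|_t$ determines $a$, and the prefix $x_{ab}|_s$ determines $(a,b)$.

Every set $S$ of size $L^{99km}\ge(4q^2L^2)^{3km}$ contains a configuration. To see this, apply Lemma 6 with $Q=q^2$ and $j=3km$, and use Lemma 4 to find an edge $(u,t,v,s)$ inside $D$. Choose $\nu\in S_u$, and choose $q^2$ vertices $z_{bc}\in S$ extending $\nu1$. Choose $\nu_1,\dots,\nu_q\in S_v$ extending $\nu0$, with distinct prefixes of length $t$. For each $a$, choose $q$ vertices $y_{ac}\in S$ extending $\nu_a1$, and $q$ vertices $x_{ab}\in S$ extending $\nu_a0$ with distinct prefixes of length $s$.

Fix a configuration. For each $(a,b,c)$, consider the event that $x_{ab}y_{ac}z_{bc}$ satisfies (G1)–(G4) for $(u,t,v,s)$. Its probability is at least
$$L^{-12}\cdot L^{-1}(1-1/L)^L\ge L^{-13}/4.$$
It depends only on the labels of its three pairs, the marks $(x_{ab}|_i,z_{bc})$ with $i\ge t$, and the marks $(x_{ab}|_i,y_{ac})$ with $i\ge s$. The index of each of these random variables determines $(a,b,c)$. So the $q^3$ events are independent.

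The probability that some configuration spans no edge is thus at most
$$L^4\,2^{3q^2L}\exp(-q^3L^{-13}/4)=L^4\,2^{3q^2L}\exp(-q^2L^2/4)<1.\qquad∎$$

Lemmas 5 and 7 give
$$r\big(H_k,\,2^{99km^{k+1}}\big)>2^{2^{m^k}}$$
for all large $m$. Since $r(H_k,n)$ is monotone in $n$, this proves the lower bound in Theorem 1.

## 5. The upper bound: reduction to forward 3-graphs

Assume from now on that $n$ is large. We first recall the standard fact that it suffices to find a homomorphism (compare [4, 8]).

**Lemma 8.** For every 3-graph $F$ there is a constant $C$ with the following property. If $N_0\ge2$ and every $N_0$-vertex 3-graph $G$ with $\alpha(G)<n$ admits a homomorphism from $F$, then $r(F,n)\le N_0^C$.

*Proof.* Let $f=|V(F)|$, and let $G$ have $N=N_0^C$ vertices and $\alpha(G)<n$. For every injection $\iota:[N_0]\to V(G)$, there is a map $\pi:V(F)\to[N_0]$ such that $\iota\circ\pi$ is a homomorphism. A single $\pi$ works for at least a fraction $\varepsilon=N_0^{-f}$ of the injections. Suppose that its image has $j\le f$ elements. Then at least $\varepsilon N^j/2$ tuples in $V(G)^j$ give a homomorphism when substituted for these elements. Call these tuples *good*.

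Choose lists $V_1,\dots,V_j$, each of $f$ independent uniformly random vertices. By Jensen's inequality, applied once in each coordinate, all tuples in $V_1\times\dots\times V_j$ are good with probability at least $(\varepsilon/2)^{f^j}$. A vertex is repeated with probability at most $f^4/N$, which is smaller when $C$ is large. Take an outcome with all tuples good and no repetition, and map each fibre of $\pi$ injectively into its list. This embeds $F$. ∎

Since $H_k^-$ has a homomorphism to a single edge, Lemma 8 gives $r(H_k^-,n)\le n^{O(1)}$.

**Proposition 9.** There is a constant $C$ such that the following holds for all $L\ge1$. Suppose that $G$ has at least $2^{CL\log^3n}$ vertices, that $\alpha(G)<n$, and that there is no homomorphism from $H_k$ to $G$. Then a subset of $V(G)$ can be identified with $\{0,1\}^L$ so that every edge inside it is forward, and $xx'\prec y$ implies $[x,x';y]$ in $G$.

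*Proof.* Say that a property of pairs of sets has *cost $c$* if every $U\subseteq V(G)$ with $|U|\ge2^c$ contains disjoint sets $X,Y$, each of size at least $2^{-c}|U|$, such that $(X,Y)$ has the property. If $|U|\ge2^{cd}$, we can *iterate to depth $d$*. This gives nested sets $U_\nu\subseteq U$ for $|\nu|\le d$, each of size at least $2^{-cd}|U|$, such that every pair $(U_{\nu0},U_{\nu1})$ has the property.

An $XXY$ edge is an edge with two vertices in $X$ and one in $Y$.

*Step 1.* Call $(X,Y)$ *separated* if there is an edge $def$ such that $xef$ and $dyf$ are edges for all $x\in X$ and $y\in Y$. This property has cost $4\log n$.

Indeed, a set $U$ of size $N\ge n^4$ spans at least $\binom N3/\binom n3\ge N^3/n^3$ edges. Repeatedly delete all edges through any pair that lies in at least one but fewer than $N/n^3$ remaining edges. Fewer than $N^3/n^3$ edges are deleted, so some edge $def$ survives. The neighbourhoods of $ef$ and $df$ contain disjoint sets of size $\lfloor N/(2n^3)\rfloor\ge N/n^4$.

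*Step 2.* Call $(X,Y)$ *one-way* if there is no $XYY$ edge and $x\to y$ for all $x\in X$, $y\in Y$. This property has cost $O(\log^2n)$.

If a separated pair has an $XXY$ edge, then $x\to y$ for all $x\in X$, $y\in Y$. Symmetrically, an $XYY$ edge gives $y\to x$. Choose $d=O(\log n)$ with $2^d\ge\max\{n,r(H_k^-,n)\}$, and iterate Step 1 to depth $2d$. If some pair has exactly one of the two kinds of edge, we are done, after swapping its sets if necessary.

Otherwise, colour an internal node red if its pair has both kinds of edge, and blue if it has neither. A two-coloured complete binary tree of depth $a+b$ has $2^a$ leaves whose pairwise lowest common ancestors are all red, or $2^b$ leaves for which they are all blue. (Use induction on both subtrees, decreasing the parameter for the colour of the root.) Take $a=b=d$, and pick a vertex from each of the resulting $2^d$ leaf sets.

In the blue case these vertices are independent, which is impossible. In the red case $x\to y$ holds for any two distinct chosen vertices. They contain a copy of $H_k^-$, which then extends to a homomorphism from $H_k$. This is also impossible.

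*Step 3.* Call $(X,Y)$ *bracketed* if there is no $XYY$ edge and $[x,x';y]$ holds for all $x,x'\in X$, $y\in Y$. This property has cost $O(\log^3n)$.

Iterate Step 2 to depth $\lceil\log (2n)\rceil$. We obtain sets $U_1,\dots,U_{2n}$ such that $(U_i,U_j)$ is one-way whenever $i<j$. Pick a vertex from each set with odd index. These $n$ vertices span an edge $abc$, say with $a\in U_i$, $b\in U_j$, $c\in U_l$ and $i<j<l$. Then $(U_{i+1},U_{l+1})$ is bracketed.

Finally, iterate Step 3 to depth $L$ and pick one vertex from each leaf set. ∎

For the rest of the proof, put
$$m=\big\lceil(\log n)^{1/(k+1)}\big\rceil,\qquad w=2^{m^k},\qquad\text{so that}\quad w^m\ge n.$$

**Proposition 10.** There is an integer $L=2^{O(m^k)}$ with the following property. Let $G$ be a 3-graph on $\{0,1\}^L$ with all edges forward and $\alpha(G)<n$. Then there is a homomorphism from the core of $H_k$ to $G$ under which $op_{i+1}\prec p_i$ for all $i<8k$, and $oq_i\prec p_i$ for all $q_i$.

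Propositions 9 and 10 together show that every 3-graph with at least $2^{CL\log^3n}$ vertices and independence number below $n$ admits a homomorphism from $H_k$. By Lemma 8,
$$\log\log r(H_k,n)\le\log L+O(\log\log n)=O\big((\log n)^{k/(k+1)}\big).$$
It remains to prove Proposition 10.

## 6. Proof of Proposition 10

### 6.1 Windows, trees and systems

Define
$$R_0=1,\qquad D_j=4(R_{j-1}+1),\qquad R_j=D_j^{2m},\qquad R=R_k.$$
Then $R=2^{O(m^k)}$. Let $K=2^{Cm^k}$ for a large integer constant $C$, and put
$$\mu=mw(1+\log K+2m\log w),\qquad \lambda=m\mu,\qquad L=RK.$$
If $C$ is large enough, then
$$K\ge R^4+4^m(\lambda+1).\tag{3}$$

Divide the $L$ coordinates into $R$ consecutive *windows* of length $K$, numbered $1,\dots,R$. For $x\ne y$, let $\omega(x,y)$ be the window containing the first coordinate where they differ. An *$i$-cell* is the cylinder of a word of length $iK$.

An *$(i,\tau)$-tree* is a nonempty subset $S$ of an $i$-cell such that, for $i\le j<R$, every $j$-cell meeting $S$ contains at least $2^\tau$ different $(j+1)$-cells meeting $S$. We call $\tau$ its *thickness*. Thickness is a lower bound, so it may always be decreased. A *$\tau$-tree* is a $(0,\tau)$-tree. We use two facts.

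* **(T1)** If $j\ge i$, every nonempty intersection of an $(i,\tau)$-tree with a $j$-cell is a $(j,\tau)$-tree.
* **(T2)** If an $(i,\tau)$-tree is coloured with $c$ colours, it contains a monochromatic $(i,\tau-\log c)$-tree.

For (T2), use downward induction on $i$: find a monochromatic tree in each $(i+1)$-cell met, and keep those of the most common colour.

Say that a pair $x<z$ is *tagged in window $t$* if $t>\omega(x,z)$ and there is an edge $qpz$ with $xq\prec p$ and $\omega(x,p)=t$.

For a vertex $x$, define an ordered 4-graph $\mathcal F_x$ on $[R]$. An increasing tuple $(u,t,v,s)$ is an edge if $G$ has an edge $x<y<z$ such that

* $\omega(x,z)=u$ and $(x,z)$ is tagged in $t$;
* $\omega(x,y)=v$ and $(x,y)$ is tagged in $s$.

The whole cube is a $K$-tree, and there are at most $2^{R^4}$ possibilities for $\mathcal F_x$. By (T2), there is a $(K-R^4)$-tree $S_0$ on which $\mathcal F_x$ is constant. In this section, $\mathcal F$ denotes this common value.

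**It suffices to find an order-preserving copy of $P_k$ in $\mathcal F$.** Given such a copy, take any $o\in S_0$. For each edge of the copy, the definition of $\mathcal F_o$ supplies the three edges in (2), with $oq_i\prec p_i$. Moreover, $o<p_i$ for all $i$, and $\omega(o,p_i)$ is strictly increasing in $i$. Hence $op_{i+1}\prec p_i$, as required.

Let $A,B$ be nonempty sets of windows, and let $i=\max(A\cup B)$. An *$(A,B)$-system of order $M$ and thickness $\tau$* is a family of $M$ disjoint $(i,\tau)$-trees such that:

* no edge of $G$ meets three different members;
* if $x<z$ lie in different members, then $\omega(x,z)\in A$ and $(x,z)$ is tagged in a window of $B$.

Its members lie in distinct $i$-cells. If $i'<\min(A\cup B)$, the whole system lies in one $i'$-cell. By (T1), we may enlarge $A$ and $B$ at the price of shrinking the members, keeping the same order and thickness. Picking one vertex from each member gives an independent set, so **no system has order $w^m$**.

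A *fan* on two windows $u<t$ is a $(\{u\},\{t\})$-system of order $w$.

### 6.2 Finding and composing systems

**Lemma 11.** Let $S$ be a $\tau$-tree with $\tau\ge\lambda$, and let $Q$ be a set of $m$ windows. Then $S$ contains a fan of thickness $\tau-\lambda$ on two windows of $Q$.

*Proof.* Suppose not. Write $Q=\{u_1>\dots>u_m\}$ and $\tau_j=\tau-\lambda+j\mu$. We prove the following by induction on $j=1,\dots,m$:

> Every $(u_j-1,\tau_j)$-tree $Y\subseteq S$ contains an independent set of size $w^j$ in which every pair has $\omega$-value in $\{u_1,\dots,u_j\}$.

By (T1), the case $j=m$ contradicts $\alpha(G)<n$.

We perform $mw$ rounds, shrinking $Y$ in each. In a round, let $X$ be the intersection of $Y$ with the first $u_j$-cell that meets it. By (T1) and induction, $X$ contains an independent set $J$ of size $w^{j-1}$ with all $\omega$-values in $\{u_1,\dots,u_{j-1}\}$. When $j=1$, take a single vertex.

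Colour each $z\in Y\setminus X$ by the following data:

* the number $\delta(x,z)$, which is the same for all $x\in X$;
* a pair $q<p$ in $J$ such that $qpz$ is an edge, or the symbol "free" if there is no such pair.

There are at most $Kw^{2m}$ colours. Use (T2) to replace $Y$ by a monochromatic tree in $Y\setminus X$. Deleting $X$ lowers the thickness by at most 1, so the round lowers it by at most $\mu/(mw)$. The thickness before each round is therefore at least $\tau_{j-1}+1\ge1$, and all rounds can be carried out.

Let $x\in X$, and let $y,z$ be distinct vertices of the new $Y$. Then $x<y,z$, $\omega(x,y)=u_j$, and $\delta(x,y)=\delta(x,z)<\delta(y,z)$. Therefore
$$xyz\text{ is not forward, and so is not an edge.}\tag{4}$$

If the chosen colour is free, give the round type "free". Otherwise the colour specifies a pair $q<p$, and we give the round type $t=\omega(q,p)$. In this case let $X'$ be the intersection of $X$ with the $t$-cell containing $q$. It is a $(t,\tau-\lambda)$-tree. For every $x\in X'$ and every $z$ in the new $Y$, the edge $qpz$ tags $(x,z)$ in $t$.

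There are at most $m$ types, so some $w$ rounds have the same type. If this type is a window $t$, then by (4) their sets $X'$ form a fan on $u_j<t$, contrary to assumption. So they are free.

The union of their sets $J$ is independent. Indeed, by (4), the two smallest vertices of an edge would lie in the same set $J$. The third vertex can lie neither in that set, which is independent, nor in a later one, because the round is free. This union has size $w^j$ and the required $\omega$-values. ∎

For sets of windows, $A<A'$ means that every element of $A$ is less than every element of $A'$.

**Lemma 12.** Suppose that $A\cup B<A'\cup B'$ and that $\mathcal F$ has no edge in $A\times B\times A'\times B'$. Let $S\subseteq S_0$ be a $\tau$-tree, and let $\sigma\le\tau-1$. Assume that:

1. every $(\tau-1)$-tree in $S$ contains an $(A,B)$-system of order $M$ and thickness $\sigma$;
2. every $\sigma$-tree in $S$ contains an $(A',B')$-system of order $M'$ and thickness $\sigma'$.

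Then $S$ contains an $(A\cup A',B\cup B')$-system of order $MM'$ and thickness $\sigma'$.

*Proof.* Put $i=\max(A\cup B)$. Call an $i$-cell *bad* if it contains an $(i,\sigma)$-tree in $S$ that has no system as in assumption 2. By (T2), there is a $(\tau-1)$-tree $S'\subseteq S$ that meets only bad cells or meets no bad cell.

In the first case, take a witnessing tree in each $i$-cell that meets $S'$. Their union is a $\sigma$-tree. Every $(A',B')$-system lies in a single $i$-cell, so this union contradicts assumption 2.

Thus $S'$ meets no bad cell. Take an $(A,B)$-system in $S'$ as in assumption 1. Inside each of its members, take an $(A',B')$-system as in assumption 2. The resulting $MM'$ trees satisfy the condition on pairs.

Suppose an edge $x<y<z$ meets three of these trees. Its vertices lie neither in three different members of the first system nor all in one. So exactly two lie in the same member. These two form the closest pair, so they are $x$ and $y$.

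Now $\omega(x,z)=u\in A$, and $(x,z)$ is tagged in some $t\in B$. Likewise $\omega(x,y)=v\in A'$, and $(x,y)$ is tagged in some $s\in B'$. We have $u<t<v<s$. Hence $(u,t,v,s)$ is an edge of $\mathcal F_x=\mathcal F$, a contradiction. ∎

### 6.3 Finding $P_k$

**Lemma 13.** For $0\le j\le k$, every set of $R_j$ windows contains an order-preserving copy of $P_j$ in $\mathcal F$.

*Proof.* We use induction on $j$; the case $j=0$ is trivial. Let $j\ge1$ and $D=D_j$. Suppose that a set $I_0$ of $R_j=D^{2m}$ windows contains no copy of $P_j$.

**Claim A.** Let $d\ge1$ be an integer. Every $I\subseteq I_0$ with $|I|\ge Dd$ contains a window $c$ and sets $I_1,I_2$ of size $d$ such that one of the following holds:

* (i) $c<I_1<I_2$, and $\mathcal F$ has no edge in $\{c\}\times I_1\times I_2\times I_2$;
* (ii) $I_2<I_1<c$, and $\mathcal F$ has no edge in $I_2\times I_2\times I_1\times\{c\}$.

*Proof.* Choose $R_{j-1}$ elements of $I$ so that each of the $R_{j-1}+1$ gaps they leave contains at least $2d+1$ elements of $I$. The chosen elements contain a copy of $P_{j-1}$. Take a set $I^-\subseteq I$ between its head and body, and a set $I^+\subseteq I$ between its body and tail, each of size $2d+1$. If $j=1$, take $I^-<I^+$ from the two gaps.

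Put $u'=\min I^-$ and $s=\max I^+$. Since $I$ contains no $P_j$, at least one of the following is missing from $\mathcal F$:

* an edge $(u',t',v',s')$ with $t',v',s'\in I^+\setminus\{s\}$;
* an edge $(u,t,v,s)$ with $u,t,v\in I^-\setminus\{u'\}$.

In the first case, (i) holds with $c=u'$ and the two halves of $I^+\setminus\{s\}$. In the second, (ii) holds with $c=s$ and the two halves of $I^-\setminus\{u'\}$. □

Each application of Claim A will either multiply the order of a system by $w$, or enlarge a set of windows with no fans between them. Lemma 11 limits how often the second can happen. Put $T_i=2^i(\lambda+1)-1$, so that $T_0=\lambda$ and $T_i=2T_{i-1}+1$.

**Claim B.** Let $a\ge0$ be an integer, let $Q$ be a set of at most $m$ windows, and put $i=a+m-|Q|$. Let $I\subseteq I_0\setminus Q$ have size at least $D^i$, and let $S\subseteq S_0$ be a $\tau$-tree with $\tau\ge T_i$. Suppose that $S$ has no fan of thickness $\tau-T_i$ with one of its windows in $Q$ and the other in $Q\cup I$. Then $S$ contains an $(I,I)$-system of order $w^a$ and thickness $\tau-T_i$.

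*Proof.* We use induction on $i$. If $a=0$, the conclusion follows from (T1). If $|Q|=m$, the hypothesis contradicts Lemma 11. So assume that $a\ge1$ and $|Q|<m$. Put $T=T_{i-1}$, and take $c,I_1,I_2$ from Claim A with $d=D^{i-1}$.

Let $\sigma\in\{\tau-1,\ \tau-1-T\}$, and let $S'\subseteq S$ be any $\sigma$-tree. Then $\sigma\ge T$ and $\sigma-T\ge\tau-T_i$. So $S'$ has no fan of thickness $\sigma-T$ with one window in $Q$ and the other in $Q\cup I$. Induction with the parameters $(a-1,Q,I_2)$ gives:
$$S'\text{ contains an }(I_2,I_2)\text{-system of order }w^{a-1}\text{ and thickness }\sigma-T.\tag{5}$$

Suppose that $S'$ has no fan of thickness $\sigma-T$ on $c$ and a window of $I_1$. Then induction with the parameters $(a,Q\cup\{c\},I_1)$ gives an $(I_1,I_1)$-system of order $w^a$ and thickness $\sigma-T$, and we are done. We may therefore assume, for every such $\sigma$ and $S'$, that
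$$S'\text{ contains a fan of thickness }\sigma-T\text{ on }c\text{ and a window of }I_1.\tag{6}$$

Now apply Lemma 12, with $\sigma=\tau-1-T$ and $\sigma'=\tau-1-2T=\tau-T_i$.

* In case (i), take $(A,B,A',B')=(\{c\},I_1,I_2,I_2)$. Assumption 1 follows from (6), and assumption 2 from (5).
* In case (ii), take $(A,B,A',B')=(I_2,I_2,I_1,\{c\})$. Assumption 1 follows from (5), and assumption 2 from (6).

In both cases we obtain a system of order $w^a$ and thickness $\tau-T_i$, all of whose windows lie in $I$. □

Apply Claim B with $a=m$, $Q=\varnothing$, $I=I_0$ and $S=S_0$. Here $i=2m$, and $K-R^4\ge T_{2m}$ by (3). We obtain a system of order $w^m$, which is impossible. This proves Lemma 13. ∎

The case $j=k$ of Lemma 13 gives a copy of $P_k$ in $\mathcal F$. This proves Proposition 10 and completes the proof of Theorem 1. ∎
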